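\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{notation}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathbf d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{\bf Concentration on unstable minimal hypersurfaces for anisotropic
Allen--Cahn systems with general potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\bf Abstract:}
We consider critical points $u:M\to\R^k$ of the energy
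\[
\int_M \frac\e2\sum_{a=1}^k F(x,du^a)^2+\frac{W(u)}\e
\]
on a closed manifold. Here $F$ is a smooth uniformly convex anisotropy and $W$
is a multi-well potential whose wells may be manifolds. We prove that every
separating $F$-minimal hypersurface which is nondegenerate, possibly up to
symmetries, is the multiplicity one limit interface of critical points as
$\e\to0$, whatever its Morse index. This extends theorems of Pacard and
Ritor\'e and of De Philippis and Pigati from the isotropic scalar equation to
anisotropic equations and to systems. For real analytic $M$ and $F$, we obtain
the same concentration on every isolated degenerate hypersurface with a
nontrivial critical group. The proofs use no monotonicity formula, and no
uniqueness or nondegeneracy of the one-dimensional transition profiles. They
rest on a differential inequality for a relative energy along a finite
dimensional family of diffeomorphisms.}

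\section{Introduction and main results}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$.
This paper concerns the anisotropic Allen--Cahn system
\begin{equation}\label{eq}
-\e^2\dv\big(\partial_\alpha G(x,du^a)\big)+\partial_aW(u)=0
\quad\text{in }M,\qquad a=1,\dots,k,
\end{equation}
where $\e>0$ is small, $G=\frac12F^2$, and $F(x,\cdot)$ is a norm on $T_x^*M$.
Its weak solutions are the critical points of
\[
E_\e(u)=\int_Me_\e(u),\qquad
e_\e(u)=\e\sum_{a=1}^kG(x,du^a)+\frac{W(u)}\e .
\]
The zeros of $W$ represent pure phases, and $F$ describes how the surface
tension depends on position and direction. In the limit $\e\to0$, the cost of
separating two phases along the boundary of a set $D$ is a multiple of
\[
\F(D)=\int_{\partial^*D}F(x,\nu)\,d\mathcal H^{n-1},
\]
where $\nu$ is the outer unit conormal; see \cite{Modica,Baldo,Bouchitte}.

A basic problem is to decide which critical points of $\F$ are limits of
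solutions of \eqref{eq}. For isolated local minimizers this follows from
$\Gamma$-convergence \cite{KS}. For saddle points, Jerrard and Sternberg
\cite{JS} showed that $\Gamma$-convergence gives critical points with the
correct limiting energy, but that in general it does not give their
convergence. For the classical equation, that is, for $k=1$ and
$F(x,\alpha)=|\alpha|$, Pacard and Ritor\'e \cite{PR} proved that every
nondegenerate separating minimal hypersurface is a limit interface. Caju and
Gaspar \cite{CG} allowed Jacobi fields generated by isometries. De Philippis
and Pigati \cite{DPP}, building on \cite{JS,CJS}, found a variational proof
that also applies in codimension two. Some hypothesis on the hypersurface is
necessary \cite{Man}; see also \cite{ChenGaspar}.

Much less is known for the other cases of \eqref{eq}. For $k=1$ and general
$F$, De Rosa and Pigati \cite{DRP} recently proved that solutions with bounded
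energy and index concentrate on $F$-stationary integral varifolds. Chen and Lan
\cite{CL} proved that smooth strictly stable limit interfaces have multiplicity
one. These results start from a sequence of solutions. To our knowledge, the
existence of solutions near a prescribed unstable hypersurface has remained
open, both for general $F$ and for systems with general $W$. We solve this
problem for smooth two-phase interfaces.

Put $d_W(z,z')=\inf\int\sqrt{2W(q)}\,|q'|$, where the infimum is taken over
Lipschitz curves $q$ from $z$ to $z'$. Our assumptions are the following.
\begin{itemize}
\item[(F)] $F$ is smooth and positive off the zero section,
$F(x,t\alpha)=|t|F(x,\alpha)$ for $t\in\R$, and
$\partial^2_\alpha G(x,\alpha)$ is positive definite for $\alpha\ne0$.
\item[(W1)] $W\in C^1(\R^k)$ is nonnegative, and $W^{-1}(0)$ is a disjoint
union of nonempty compact sets $Z_0,\dots,Z_L$ with $L\ge1$. Any two points of
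$Z_j$ are joined by a Lipschitz curve in $Z_j$.
\item[(W2)] $|\nabla W(z)|\le C(1+|z|)$, and $W(z)\ge c|z|^2$ for large $|z|$.
\item[(W3)] $\sigma:=d_W(Z_0,Z_1)<d_W(Z_0,Z_j)+d_W(Z_j,Z_1)$ for all $j\ge2$.
\end{itemize}
Condition (W3) prevents a third phase from wetting the interface. It is empty
if there are two wells, and it always holds when $Z_0,Z_1$ are two closest
wells.

Let $\Omega\subset M$ be a smooth open set with boundary $\Sigma\ne\emptyset$,
not necessarily connected. For a small function $h$ on $\Sigma$, let $\Omega_h$
be the perturbation of $\Omega$ bounded by the normal graph of $h$. Put
$\A(h)=\F(\Omega_h)$, and let $H(h)$ be the $L^2(\Sigma)$-gradient of $\A$. We
assume throughout that $\Sigma$ is \emph{$F$-minimal}, that is, $H(0)=0$. The
elements of the kernel of $\mathcal L=H'(0)$ are the \emph{Jacobi fields}. We
say that a family $(u_\e)$ \emph{concentrates on $\Sigma$} if, as $\e\to0$,
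\begin{gather*}
\int_\Omega\dist(u_\e,Z_1)^2+\int_{M\setminus\Omega}\dist(u_\e,Z_0)^2\to0,\\
e_\e(u_\e)\,d\mathrm{vol}\rightharpoonup
\sigma F(x,\nu)\,\mathcal H^{n-1}|_\Sigma\quad\text{as measures on }M.
\end{gather*}
The first result uses the following condition, which holds in particular when
$\Sigma$ is nondegenerate.
\begin{itemize}
\item[($\Sigma$1)] Every Jacobi field is the normal component of a smooth
vector field on $M$ whose flow preserves $F$ and the volume.
\end{itemize}

\begin{theorem}\label{th1}
Assume {\rm(F), (W1)--(W3)} and {\rm($\Sigma$1)}. For every sufficiently small
$\e>0$, system \eqref{eq} has a solution $u_\e$ with the following properties.
\begin{itemize}
\item[\rm(i)] The family $(u_\e)$ concentrates on $\Sigma$.
\item[\rm(ii)] Suppose that $Z_1=\{z_1\}$ and that $W$ is $C^2$ near $z_1$ with
$D^2W(z_1)>0$. Then $|u_\e-z_1|\le C_K\exp(-c_K/\e)$ on each compact set
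$K\subset\Omega$. The analogous statement holds for $Z_0$ and
$M\setminus\overline\Omega$.
\end{itemize}
\end{theorem}

Next we allow Jacobi fields that do not come from symmetries. Let
$\phi=(\phi_1,\dots,\phi_\ell)$ be an orthonormal system of eigenfunctions of
$\mathcal L$ for all its nonpositive eigenvalues
$\lambda_1\le\dots\le\lambda_\ell$. By the implicit function theorem, for each
$p\in\R^\ell$ near $0$ there is a unique small $h_p\in C^{2,1/2}(\Sigma)$ with
\begin{equation}\label{hp}
\int_\Sigma h_p\,\phi=p,\qquad
H(h_p)\in\operatorname{span}\{\phi_1,\dots,\phi_\ell\}.
\end{equation}
The critical points of the reduced area $m(p)=\A(h_p)$ correspond to the
$F$-minimal graphs near $\Sigma$. We consider two conditions on $m$.
\begin{itemize}
\item[($\Sigma$2)] The point $0$ is an isolated critical point of $m$, and for
some $j$ the critical group
\[
C_j(m,0)=H_j\big(\{m\le m(0)\},\{m\le m(0)\}\setminus\{0\}\big)
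\]
is nontrivial.
\item[($\Sigma$3)] $|m(p)-m(0)|=o(|\nabla m(p)|)$ as $p\to0$.
\end{itemize}
If $M$, $g$ and $F$ (off the zero section) are real analytic, then so is $m$,
and ($\Sigma$3) follows from the \L ojasiewicz inequality; see \cite{Simon}.

\begin{theorem}\label{th2}
Assume {\rm(F), (W1)--(W3), ($\Sigma$2)} and {\rm($\Sigma$3)}. For every
sufficiently small $\e>0$, system \eqref{eq} has a solution $u_\e$, and the
family $(u_\e)$ concentrates on $\Sigma$.
\end{theorem}

Let us indicate why the two known methods do not apply directly. The gluing
method of \cite{PR} inverts the linearization at an approximate solution made
from the heteroclinic orbit. In our setting $G$ is not twice differentiable at
$\alpha=0$ unless $F$ is Riemannian. Moreover, for $k\ge2$ the optimal
heteroclinic orbits need not be unique \cite{ABC}, they may form a continuum,
and there can be transition layers that are not one-dimensional \cite{BLO}.
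The variational method of \cite{DPP} uses the convergence of the gradient flow
to a Brakke flow with a lower density bound. That convergence rests on
monotonicity formulas, and the anisotropic area has no such formula; see the
discussion in \cite{DRP}.

Our proofs do not describe the solutions at the scale $\e$. We construct
diffeomorphisms $\Phi_p$ that carry $\Sigma$ to the graph of $h_p$ and preserve
the $F$-unit conormal. For an arbitrary $v\in H^1$, we split
$E_\e(v\circ\Phi_p^{-1})$ into a calibration term and a remainder
$R_\e(v,p)\ge0$, and we prove that
\[
|\nabla_pR_\e(v,p)|\le CR_\e(v,p),
\]
with $C$ independent of $v$ and $\e$. It follows that, near $\Sigma$, the energy
is strictly concave along the unstable directions of $\Phi_p$. Theorem
\ref{th1} then reduces to minimizing a maximum. Concavity gives nothing in the
degenerate directions. There the same inequality yields a gradient estimate
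whose error is \emph{linear} in the energy excess, and this is precise enough
for a deformation argument.

Several ingredients have a history. The local minimality of area under finitely
many constraints is due to White \cite{White}, with a quantitative version in
\cite{IM}; our proof of it follows the penalization argument of \cite{AFM}.
Relative energies of the type used here were introduced for the Allen--Cahn
flow in \cite{FLS}; see \cite{LL,LSU} for vectorial and anisotropic variants.
The role of the normal stretching of a deformation appears in Le's second inner
variation formula \cite{Le,Gaspar}. Minimizing a maximum is the idea of the
generalized Nehari method \cite{SW}. Lower gradient bounds derived from a
balance law were used for Schr\"odinger equations in \cite{DF,ZZ}. In \cite{ZZ}
the balance is checked on a nearby function with better regularity. We do the
same, with constrained critical points as the regular functions.

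The growth condition (W2) can be removed in the two most common cases.

\begin{corollary}\label{cor}
Let $k=1$, or let $F(x,\alpha)=|\alpha|$. Then Theorems \ref{th1} and
\ref{th2} remain true if {\rm(W2)} is replaced by the condition
$\nabla W(z)\cdot z\ge0$ for large $|z|$.
\end{corollary}

In particular, for $W=\frac14(1-u^2)^2$, every nondegenerate separating
$F$-minimal hypersurface is the Hausdorff limit of the nodal sets of solutions.
The corollary also covers $W=|z|^2(1-|z|^2)^2$ on $\R^2$ and the one-constant
Landau--de Gennes energy at the isotropic--nematic transition. We do not treat
junctions or manifolds with boundary, and we do not claim uniform convergence
in Theorem \ref{th2}.

\begin{notation}\rm
We write $H^s=H^s(M;\R^k)$, and $\|\cdot\|$ for the norm of $H^1$ or of its
dual. The symbols $|D|$ and $\one_D$ denote the volume and the indicator
function of a set $D$, and $\dd=\dist(\cdot,\Sigma)$. The positive constants
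$c,C$ may change from line to line and do not depend on $\e$. We use the
summation $\sum_a$ over $a=1,\dots,k$.
\end{notation}

\section{The least area for the limiting problem}

Let $(y,s)\in\Sigma\times(-2r,2r)$ be Fermi coordinates, with $s<0$ in $\Omega$
and $d\mathrm{vol}=\vartheta(y,s)\,dy\,ds$. For $|h|<r$,
\[
\A(h)=\int_\Sigma\vartheta(y,h)\,F\big((y,h),ds-dh\big)\,dy .
\]
By (F), the integrand is smooth and has a positive definite Hessian in $dh$.
Thus $\mathcal L$ is elliptic and self-adjoint. We restrict $p$ to a small
closed ball $B\subset\R^\ell$ centered at $0$. The function $h_p(y)$ is smooth
in $(p,y)$, and differentiation of \eqref{hp} gives
\begin{equation}\label{red}
H(h_p)=\nabla m(p)\cdot\phi,\qquad \partial_{p_j}h_p|_{p=0}=\phi_j,\qquad
\nabla m(0)=0,\qquad D^2m(0)=\operatorname{diag}(\lambda_j).
\end{equation}
Write $\Omega_p=\Omega_{h_p}$ and $\Sigma_p=\partial\Omega_p$. Choose
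$\zeta\in C^\infty(M;\R^\ell)$ equal to $\phi(y)/\vartheta(y,s)$ for
$|s|\le r$, and set
\[
P(D)=\int_M\zeta\,(\one_D-\one_\Omega).
\]
Then $P(\Omega_h)=\int_\Sigma h\phi$, and in particular $P(\Omega_p)=p$.

Fix $\beta\in C_c^\infty(-r,r)$ equal to $1$ near $0$, and define
\[
\Phi_p(y,s)=\Big(y,\;s+\beta(s)\big[h_p(y)+(\tau_p(y)-1)s\big]\Big),\qquad
\tau_p(y)=\frac{F((y,h_p),ds-dh_p)}{F((y,0),ds)} .
\]
We extend $\Phi_p$ by the identity. If $B$ is small, this is a smooth family of
diffeomorphisms of $M$ with $\Phi_0=\mathrm{id}$ and $\Phi_p(\Omega)=\Omega_p$.
Let $J_p$ be the Jacobian of $\Phi_p$. In $\{|s|<r\}$ consider the $1$-form
\[
\omega_p=\frac{ds-dh_p}{F(x,ds-dh_p)} .
\]
Since $(s-h_p)\circ\Phi_p=\tau_ps$ near $\Sigma$, the choice of $\tau_p$ gives
\begin{equation}\label{conormal}
\Phi_p^*\omega_p=\omega_0\quad\text{at every point of }\Sigma .
\end{equation}
Fix $\theta\in C_c^\infty(\{|s|<r\})$ with $0\le\theta\le1$, $\theta=1$ on
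$\Sigma$ and $1-\theta\ge c\,\dd^2$ on $M$. Define the vector fields
\[
\xi_p=(\theta\circ\Phi_p^{-1})\;\partial_\alpha F(x,\omega_p).
\]

\begin{lemma}\label{cal}
For every set $D$ of finite perimeter, $\F(D)\ge\int_D\dv\xi_p$, with equality
for $D=\Omega_p$. Moreover, $\dv\xi_p=\nabla m(p)\cdot\zeta$ on $\Sigma_p$.
\end{lemma}

\begin{proof}
By convexity and homogeneity, $\alpha(\xi_p)\le F(x,\alpha)$, with equality when
$\alpha$ is the outer conormal of $\Sigma_p$. The divergence theorem gives the
first assertion. Hence $\A(h)-\int_{\Omega_h}\dv\xi_p$ is minimal at $h=h_p$,
and so $H(h_p)=\vartheta\dv\xi_p$ along $\Sigma_p$. Now use \eqref{red}.
\end{proof}

We measure the distance from $D$ to $\Omega_p$ by
\[
\D(D,p)=\int_{D\triangle\Omega_p}\dd\circ\Phi_p^{-1}.
\]
Since $|\{\dd<t\}|\le Ct$ for all $t>0$, we have
\begin{equation}\label{L1}
|D\triangle\Omega_p|^2\le C\,\D(D,p).
\end{equation}
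We need the following standard consequence of the density estimates and the
regularity theorem for almost minimizers of elliptic integrands
\cite{Bombieri,DS}.
\begin{itemize}
\item[(R)] Suppose that $|D_i\triangle\Omega|\to0$ and that, for a fixed $K$,
$\F(D_i)\le\F(D)+K|D\triangle D_i|$ for all $i$ and $D$. Then for large $i$ we
have $D_i=\Omega_{h_i}$ up to a null set, and $\|h_i\|_{C^1}\to0$.
\end{itemize}

\begin{proposition}\label{sharp}
There are $c_0,\delta_1>0$ such that, if $|D\triangle\Omega|\le\delta_1$, then
$P(D)$ is an interior point of $B$ and
\begin{equation}\label{eqsharp}
\F(D)\ge T(D):=m(P(D))+c_0\,\D(D,P(D)).
\end{equation}
The function $T$ is Lipschitz with respect to the distance $|D\triangle D'|$.
\end{proposition}

\begin{proof}
The assertion on $P(D)$ and the Lipschitz property are clear.

\textbf{Step 1. Graphs.} By the choice of $\phi$ and G\aa rding's inequality,
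$\A''(h)[w,w]\ge c\|w\|_{H^1(\Sigma)}^2$ for $h=0$ and all $w$ orthogonal to
$\phi_1,\dots,\phi_\ell$. This persists when $\|h\|_{C^1}$ is small. For such
an $h$, put $p=P(\Omega_h)$ and $w=h-h_p$. Then $\int_\Sigma w\phi=0$, and
$\A'(h_p)w=0$ by \eqref{hp}. Taylor's formula gives
$\A(h)\ge m(p)+c\|w\|_{L^2}^2$. Since $\D(\Omega_h,p)\le C\|w\|_{L^2}^2$, we can
fix $c_0$ so that \eqref{eqsharp} holds for all $C^1$-small graphs.

\textbf{Step 2. General sets.} Extend $T$ from a neighborhood of $\Omega$ to a
Lipschitz function on all measurable sets, with Lipschitz constant $K_1$.
Suppose that $\F(D_i)<T(D_i)$ and $t_i:=|D_i\triangle\Omega|\to0$. Put
$K=K_1+\|\dv\xi_0\|_\infty+1$, and let $D_i'$ minimize
\[
\F(D)-T(D)+K\big(|D\triangle\Omega|-t_i\big)^+ .
\]
The minimum is negative, so $\F(D_i')<T(D_i')$. By Lemma \ref{cal} and
$T(\Omega)=\F(\Omega)$, we have $\F(D)-T(D)\ge-(K-1)|D\triangle\Omega|$ for
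every $D$. Hence $|D_i'\triangle\Omega|\le Kt_i\to0$. Minimality also gives
$\F(D_i')\le\F(D)+2K|D\triangle D_i'|$ for every $D$. By (R), $D_i'$ is bounded
by a $C^1$-small graph for large $i$. This contradicts Step 1.
\end{proof}

\section{Preliminaries for the proofs of the main theorems}

From now on we assume (F) and (W1)--(W3). Then $E_\e$ is of class $C^1$,
coercive and weakly lower semicontinuous on $H^1$.

\subsection{Phase functions and a lower energy bound}

Set
\[
\varsigma(z)=d_W(z,Z_0)+d_W(z,Z_1),\qquad
\varphi(z)=\frac{\sigma\,d_W(z,Z_0)}{\varsigma(z)} .
\]
We have $\varsigma\ge\sigma>0$, and $\varsigma>\sigma$ on $Z_j$ for $j\ge2$ by
(W3). The function $\varphi$ takes values in $[0,\sigma]$ and is constant on
each well. It equals $0$ on $Z_0$ and $\sigma$ on $Z_1$. Since
$|\nabla d_W(\cdot,Z_j)|\le\sqrt{2W}$ a.e., the quotient rule gives
$|\nabla\varphi|\le(\sigma/\varsigma)\sqrt{2W}$ a.e. By (W2), $\varphi$ is
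globally Lipschitz.

Choose $\psi_j\in C_c^\infty(\R^k;[0,1])$, $0\le j\le L$, with disjoint supports
and $\psi_j=1$ near $Z_j$. For $j\ge2$ we take the support so small that
$\varsigma>\sigma$ on it. Then $|\nabla\psi_j|\le C\sqrt W$. With
$\psi_*=\sum_{j\ge2}\psi_j$, there is $c_1>0$ such that
$|\nabla\varphi|\le\sqrt{2W}-c_1|\nabla\psi_*|$ a.e.

Let $u\in H^1$, and let $\varphi_i$ be mollifications of $\varphi$. Any
weak-$*$ limit point $\gamma\in L^\infty(M;\R^k)$ of $-\nabla\varphi_i(u)$
satisfies
\begin{equation}\label{chain}
d(\varphi(u))=-\sum_a\gamma_a\,du^a,\qquad
|\gamma|+c_1|\nabla\psi_*(u)|\le\sqrt{2W(u)}\quad\text{a.e.}
\end{equation}
The triangle inequality for $F$, the Cauchy--Schwarz inequality and Young's
inequality now give
\begin{equation}\label{MM}
F\big(x,d(\varphi(u))\big)+c_1F\big(x,d(\psi_*(u))\big)\le e_\e(u),\qquad
|d(\psi_j(u))|\le Ce_\e(u).
\end{equation}
We locate the interface of $u$ by the weakly continuous quantities
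\[
\cP(u)=\int_M\zeta\,(\psi_1(u)-\one_\Omega),\qquad
N(u)=\int_M|\psi_1(u)-\one_\Omega|+|\psi_0(u)-\one_{M\setminus\Omega}| .
\]

\begin{lemma}\label{lower}
The following holds if $\delta_0>0$ is small. Let $\e_i\to0$ and
$N(u_i)\le\delta_0$, and let $E_{\e_i}(u_i)$ be bounded. Along a subsequence,
there is a partition $(D_0,\dots,D_L)$ of $M$ such that
\[
\psi_j(u_i)\to\one_{D_j},\qquad
\varphi(u_i)\to\varphi_\infty:=\sum_j\varphi(Z_j)\one_{D_j}\quad\text{in }L^1,
\]
$\cP(u_i)\to p:=P(D_1)$, and $E_{\e_i}(u_i)\to\sigma m(p)+e$ for some $e\ge0$.
With $D_*=\bigcup_{j\ge2}D_j$,
\begin{equation}\label{eqlower}
\D(D_1,p)+|D_1\triangle\Omega_p|^2+|D_*|\le Ce,\qquad
\lim_iN(u_i)\le C(|p|+\sqrt e).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{MM}, the functions $\psi_j(u_i)$ are bounded in $BV$. Since
$\int W(u_i)\to0$, the distance from $u_i$ to $W^{-1}(0)$ tends to $0$ in
measure. This gives the stated convergences, for some $e\in\R$. By \eqref{MM},
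lower semicontinuity and the coarea formula,
\[
\sigma m(p)+e\ge\int_0^\sigma\F(\{\varphi_\infty>t\})\,dt+c_1\F(D_*).
\]
We have $|D_1\triangle\Omega|\le\delta_0$ and $|D_*|\le\delta_0$. For
$0<t<\sigma$, the set $\{\varphi_\infty>t\}$ lies between $D_1$ and
$D_1\cup D_*$. If $2\delta_0\le\delta_1$, Proposition \ref{sharp} shows that its
area $\F$ is at least $T(D_1)-C|D_*|$. The isoperimetric inequality gives
$\F(D_*)\ge c\,\delta_0^{-1/n}|D_*|$. Thus, for small $\delta_0$,
\[
e\ge\sigma c_0\D(D_1,p)+|D_*| .
\]
Together with \eqref{L1}, this proves the first inequality in \eqref{eqlower}.
The second follows from $\lim N(u_i)\le2|D_1\triangle\Omega|+|D_*|$ and
$|\Omega_p\triangle\Omega|\le C|p|$.
\end{proof}

Call a family $(v^\e)$ \emph{optimal} if $N(v^\e)\to0$ and
$\limsup_{\e\to0}E_\e(v^\e)\le\sigma m(0)$. An optimal family is constructed in
the Appendix.

\begin{lemma}\label{conc}
Every optimal family concentrates on $\Sigma$.
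\end{lemma}

\begin{proof}
We have $\varphi(v^\e)\to\sigma\one_\Omega$ in $L^1$. By \eqref{MM}, for each
open set $U$,
\[
\liminf_{\e\to0}\int_Ue_\e(v^\e)\ge\sigma\int_{\Sigma\cap U}F(x,\nu).
\]
The upper bound for the total energy then gives the convergence of the
measures. The distance from $v^\e$ to $Z_1$ in $\Omega$, and to $Z_0$ outside
$\Omega$, tends to $0$ in measure. It also does so in $L^2$, by (W2) and
$\int W(v^\e)\to0$.
\end{proof}

\subsection{The relative energy}

For $v\in H^1$ and $p\in B$, put $v_p=v\circ\Phi_p^{-1}$ and
$G_p(x,\alpha)=G\big(\Phi_p(x),\alpha\circ(d\Phi_p)^{-1}\big)$. Then
\begin{equation}\label{pull}
E_\e(v_p)=\int_MJ_p\Big(\e\sum_aG_p(x,dv^a)+\frac{W(v)}\e\Big).
\end{equation}
The function $G_p$ and all its derivatives in $p$ are $2$-homogeneous in
$\alpha$ and smooth for $\alpha\ne0$. They are therefore of class $C^{1,1}$ in
$\alpha$, with bounded Hessians. Hence $E_\e(v_p)$ is smooth in $p$, and
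\begin{equation}\label{C3}
\begin{minipage}{0.85\linewidth}
the derivatives in $p$ of order at most $3$ of the integrand in \eqref{pull}
are bounded by $Ce_\e(v)$.
\end{minipage}
\end{equation}
For fixed $\e$, the corresponding derivatives of $E_\e(v_p)$ are locally
Lipschitz in $v\in H^1$, uniformly in $p$.

Define
\[
R_\e(v,p)=E_\e(v_p)-\int_M\varphi(v_p)\dv\xi_p .
\]
The next proposition is the main estimate of the paper.

\begin{proposition}\label{key}
There is $C>0$ such that, for all $\e>0$, $v\in H^1$ and $p\in B$,
\[
R_\e(v,p)\ge0,\qquad|\nabla_pR_\e(v,p)|\le CR_\e(v,p).
\]
\end{proposition}

\begin{proof}
Put $\varpi_p=\Phi_p^*\omega_p$. Then $G_p(x,\varpi_p)=\frac12$, and the
pull-back of $\xi_p$ by $\Phi_p$ is $\theta\,\partial_\alpha G_p(x,\varpi_p)$.
Let $\gamma$ be as in \eqref{chain} for the map $v$; it does not depend on $p$.
Integrating by parts and changing variables, we find
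\begin{equation}\label{Rform}
R_\e(v,p)=\int_MJ_p\bigg(\sum_a\rho_p\Big(x,\sqrt\e\,dv^a,
\frac{\gamma_a}{\sqrt\e}\Big)+\frac{2W(v)-|\gamma|^2}{2\e}\bigg),
\end{equation}
where, for $\alpha\in T_x^*M$ and $b\in\R$,
\[
\rho_p(x,\alpha,b)=G_p(x,\alpha)+\frac{b^2}2
-\theta\,b\,\partial_\alpha G_p(x,\varpi_p)\cdot\alpha .
\]
The last term in \eqref{Rform} is nonnegative and independent of $p$, and
$|\nabla_pJ_p|\le CJ_p$. It is therefore enough to prove that $\rho_p\ge0$ and
$|\nabla_p\rho_p|\le C\rho_p$.

We omit $x$ from the notation and set
\[
Q_p(\alpha,\alpha')=G_p(\alpha)-G_p(\alpha')
-\partial_\alpha G_p(\alpha')\cdot(\alpha-\alpha').
\]
Since $G_p$ is even and $2$-homogeneous,
\[
\rho_p=\theta\,Q_p(\alpha,b\varpi_p)+(1-\theta)\Big(G_p(\alpha)+\frac{b^2}2\Big).
\]
Uniform convexity and $1-\theta\ge c\,\dd^2$ yield
\begin{equation}\label{rholow}
\rho_p\ge c\big(\theta|\alpha-b\varpi_p|^2+(1-\theta)|\alpha|^2+\dd^2b^2\big).
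\end{equation}
On the other hand, the Hessian bounds for $G_p$ and $\nabla_pG_p$ give
\[
|(\nabla_pQ_p)(\alpha,\alpha')|\le C|\alpha-\alpha'|^2,\qquad
|\partial_{\alpha'}Q_p(\alpha,\alpha')|\le C|\alpha-\alpha'|\quad(\alpha'\ne0).
\]
By \eqref{conormal}, $\nabla_p\varpi_p$ vanishes on $\Sigma$. Hence
$|\nabla_p\varpi_p|\le C\dd$ on the support of $\theta$. The covector
$b\varpi_p$ is nonzero if $b\ne0$, and it is independent of $p$ if $b=0$. In
both cases,
\[
|\nabla_p\rho_p|\le C\theta|\alpha-b\varpi_p|^2
+C\theta|\alpha-b\varpi_p|\,|b|\,\dd+C(1-\theta)|\alpha|^2 .
\]
By \eqref{rholow}, the right-hand side is at most $C\rho_p$.
\end{proof}

Put $\zeta_p=J_p\,\zeta\circ\Phi_p$ and $\Xi_p=J_p\,(\dv\xi_p)\circ\Phi_p$.
Lemma \ref{cal} and the identity $P(\Omega_p)=p$ give
\begin{align}
E_\e(v_p)&=\sigma m(p)+R_\e(v,p)
+\int_M\big(\varphi(v)-\sigma\one_\Omega\big)\,\Xi_p,\label{Eid}\\
\cP(v_p)&=p+\int_M\big(\psi_1(v)-\one_\Omega\big)\,\zeta_p .\label{Pid}
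\end{align}
Also by Lemma \ref{cal}, the smooth function
$\Xi_p^0=\Xi_p-\nabla m(p)\cdot\zeta_p$ vanishes on $\Sigma$ for every $p$. Thus
\begin{equation}\label{Xi}
|\Xi_p^0|+|\nabla_p\Xi_p^0|\le C\dd .
\end{equation}

\begin{corollary}\label{C2}
If $(v^\e)$ is optimal, then $E_\e(v^\e_p)\to\sigma m(p)$ in $C^2(B)$, and
$\cP(v_p^\e)\to p$ uniformly on $B$.
\end{corollary}

\begin{proof}
By \eqref{Eid} at $p=0$, we have $R_\e(v^\e,0)\to0$. Proposition \ref{key} and
Gronwall's inequality give $R_\e(v^\e,p)\to0$ uniformly on $B$. By \eqref{Eid}
and \eqref{Pid}, both convergences hold uniformly. The functions
$E_\e(v_p^\e)$ are bounded in $C^3(B)$ by \eqref{C3}, so they converge in
$C^2(B)$.
\end{proof}

\subsection{Regularity and compactness for fixed $\e$}

\begin{lemma}\label{fixed}
After decreasing $\delta_0$, the following hold for each $\e>0$.
\begin{itemize}
\item[\rm(i)] If $E_\e'(u)$ is represented by an $L^2$ function, then
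$u\in H^2$.
\item[\rm(ii)] If $N(u)\le\delta_0$, then $\cP'(u):H^1\to\R^\ell$ is onto.
\item[\rm(iii)] Suppose that $N(u_i)\le\delta_0$, that $E_\e(u_i)$ is bounded,
and that $\|E_\e'(u_i)-\mu_i\cdot\cP'(u_i)\|\to0$ for some $\mu_i\in\R^\ell$.
Then $(u_i,\mu_i)$ has a convergent subsequence in $H^1\times\R^\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Each component satisfies $\dv\partial_\alpha G(x,du^a)\in L^2$. The field
$\partial_\alpha G$ is Lipschitz and strongly monotone in $\alpha$, and in
charts $|\partial_x\partial_\alpha G|\le C|\alpha|$. The usual difference
quotient argument applies.

(ii) If $\mu\cdot\cP'(u)=0$, then $(\mu\cdot\zeta)\nabla\psi_1(u)=0$ a.e., and
so $(\mu\cdot\zeta)\,d(\psi_1(u))=0$. Take
$X=\beta(s)(\mu\cdot\phi)\partial_s$. The integral of $\dv((\mu\cdot\zeta)X)$
over $\Omega$ equals $|\mu|^2$. Hence
\[
0=\int_M\psi_1(u)\dv\big((\mu\cdot\zeta)X\big)\ge(1-CN(u))|\mu|^2,
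\]
and $\mu=0$.

(iii) Along a subsequence, $u_i\rightharpoonup u$ in $H^1$ and $u_i\to u$ in
$L^2$. Then $N(u)\le\delta_0$, and $\cP'(u_i)\to\cP'(u)$ in norm. By (ii), the
$\mu_i$ are bounded. Testing with $u_i-u$ and using the strong monotonicity of
$\partial_\alpha G$, we obtain $du_i\to du$ in $L^2$.
\end{proof}

We will also use the fact that, for $v\in H^2$, the map $p\mapsto v_p$ is of
class $C^1$ with values in $H^1$. The same is true for the composition of $v$
with any smooth flow.

\section{Existence of critical points}

\subsection{A minimum of maxima}\label{secND}

In this subsection we assume ($\Sigma$1). Let $\iota$ be the number of negative
eigenvalues of $\mathcal L$. By \eqref{red}, we can choose a closed ball
$B^-\subset B\cap(\R^\iota\times\{0\})$, centered at $0$, and $c_2>0$ such that
the Hessian of $\sigma m|_{B^-}$ is at most $-3c_2$. If $\iota=0$, then
$B^-=\{0\}$. Choose $\Lambda>0$ such that
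\begin{equation}\label{Lam}
\sigma m(p)+\Lambda|p|^2\ge\sigma m(0)+|p|^2\quad\text{for }p\in B,
\end{equation}
and define
\[
I_\e(v)=\max_{t\in B^-}E_\e(v_t)+\Lambda|\cP(v)|^2 .
\]
This functional is coercive and weakly lower semicontinuous. It therefore has a
minimizer $v^\e$ on the weakly closed set $\{N\le\delta_0\}$.

\begin{proposition}\label{ND}
The family $(v^\e)$ is optimal. For small $\e$, the function
$t\mapsto E_\e(v^\e_t)$ has a unique maximum point $t_\e$ in $B^-$, and
$t_\e\to0$. Moreover, $\cP(v^\e)=0$, and $u_\e:=v^\e_{t_\e}$ is a critical point
of $E_\e$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Localization.} Compare $v^\e$ with the optimal family of the
Appendix. By Corollary \ref{C2},
\[
\limsup_{\e\to0}\big(E_\e(v^\e)+\Lambda|\cP(v^\e)|^2\big)
\le\limsup_{\e\to0}I_\e(v^\e)\le\sigma m(0).
\]
Apply Lemma \ref{lower} to any subsequence. It gives
$\sigma m(p)+e+\Lambda|p|^2\le\sigma m(0)$, so $p=0$ and $e=0$ by \eqref{Lam}.
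Hence $N(v^\e)\to0$ by \eqref{eqlower}, and $(v^\e)$ is optimal. By Corollary
\ref{C2}, for small $\e$ the Hessian of $t\mapsto E_\e(v_t^\e)$ is at most
$-2c_2$ on $B^-$. The maximum point $t_\e$ is unique and tends to $0$, and the
gradient in $t$ vanishes there.

\textbf{Step 2. The Euler--Lagrange equation.} Write $v=v^\e$ and $u=u_\e$.
Suppose that $N(w)\le\delta_0$ and that the Hessian of $t\mapsto E_\e(w_t)$ is
at most $-c_2$ on $B^-$. Taylor's formula at $t_\e$ and the inequality
$I_\e(v)\le I_\e(w)$ give
\begin{equation}\label{almost}
E_\e(v_{t_\e})+\Lambda|\cP(v)|^2\le E_\e(w_{t_\e})+\Lambda|\cP(w)|^2
+\frac1{2c_2}\Big|\nabla_tE_\e(w_t)\big|_{t=t_\e}\Big|^2 .
\end{equation}
This applies to every $w$ close to $v$ in $H^1$, and for fixed $\e$ the last
term is then $O(\|w-v\|^2)$. Hence $v$ is a critical point of
$w\mapsto E_\e(w_{t_\e})+\Lambda|\cP(w)|^2$. In other words,
\begin{equation}\label{EL}
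E_\e'(u)z=-2\Lambda\,\cP(v)\cdot\cP'(v)(z\circ\Phi_{t_\e})
\quad\text{for all }z\in H^1 .
\end{equation}
By Lemma \ref{fixed} (i), $u\in H^2$.

\textbf{Step 3. The multiplier vanishes.} For $j\le\iota$, let
$X_j=(\partial_{t_j}\Phi_t)\circ\Phi_t^{-1}$ at $t=t_\e$. Then
$\partial_{t_j}v_t=-du(X_j)$ at $t=t_\e$, so $E_\e'(u)[du(X_j)]=0$ by Step 1.
For $j>\iota$, let $X_j$ be a vector field given by ($\Sigma$1) with normal
component $\phi_j$. Its flow leaves $E_\e$ invariant, so again
$E_\e'(u)[du(X_j)]=0$.

Put $Y_j=\Phi_{t_\e}^*X_j$, so that $du(X_j)\circ\Phi_{t_\e}=dv(Y_j)$. As
$\e\to0$, the field $Y_j$ converges smoothly to a field whose normal component
on $\Sigma$ is $\phi_j$. Therefore
\[
\cP_l'(v)[dv(Y_j)]=-\int_M\psi_1(v)\dv(\zeta_lY_j)
\longrightarrow-\int_\Sigma\phi_l\phi_j=-\delta_{lj}.
\]
Taking $z=du(X_j)$, $1\le j\le\ell$, in \eqref{EL}, we conclude that
$\cP(v)=0$ for small $\e$. Hence $E_\e'(u)=0$.
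\end{proof}

\subsection{Gradient estimate}

The following estimate uses none of ($\Sigma$1)--($\Sigma$3).

\begin{proposition}\label{grad}
There are $e_0,C>0$ with the following property. Suppose that $\e_i\to0$,
$N(u_i)\le\delta_0$, and
\[
E_{\e_i}'(u_i)=\mu_i\cdot\cP'(u_i),\qquad\cP(u_i)\to p,\qquad
E_{\e_i}(u_i)\to\sigma m(p)+e,
\]
where $e\le e_0$. Then
\[
\limsup_{i\to\infty}|\mu_i-\sigma\nabla m(p)|
\le C\big(e+\sqrt e\,|\nabla m(p)|\big).
\]
\end{proposition}

\begin{proof}
We may pass to a subsequence as in Lemma \ref{lower}. Put
$v^i=u_i\circ\Phi_p$, so that $v^i_p=u_i$. By Lemma \ref{fixed} (i),
$v^i\in H^2$. We can therefore test the equation with
$\partial_{q_j}v_q^i$ at $q=p$, and we obtain the balance law
\begin{equation}\label{balance}
\nabla_qE_{\e_i}(v_q^i)\big|_{q=p}
=\nabla_q\big(\mu_i\cdot\cP(v_q^i)\big)\big|_{q=p}.
\end{equation}
Let $f$ and $f_1$ be the $L^1$ limits of $\varphi(v^i)-\sigma\one_\Omega$ and
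$\psi_1(v^i)-\one_\Omega$. By \eqref{eqlower},
\[
\|f-\sigma f_1\|_{L^1}+\int_M|f|\,\dd\le Ce,\qquad
\|f\|_{L^1}+\|f_1\|_{L^1}\le C\sqrt e .
\]
Since $\cP(u_i)\to p$, identity \eqref{Pid} gives $\int f_1\zeta_p=0$. Hence
$|\int f\zeta_p|\le Ce$. Now write $\Xi_q=\nabla m(q)\cdot\zeta_q+\Xi^0_q$ and
use \eqref{Xi}. We get
\[
\Big|\int_Mf\,\Xi_p\Big|\le Ce,\qquad
\Big|\int_Mf\,\nabla_q\Xi_q\big|_{q=p}\Big|
\le C\big(e+\sqrt e\,|\nabla m(p)|\big).
\]
The first inequality and \eqref{Eid} show that $R_{\e_i}(v^i,p)\le Ce+o(1)$.
By Proposition \ref{key}, the gradient of $R_{\e_i}(v^i,\cdot)$ at $p$ satisfies
the same bound. Differentiating \eqref{Eid}, we see that the left-hand side of
\eqref{balance} equals
\[
\sigma\nabla m(p)+O\big(e+\sqrt e\,|\nabla m(p)|\big)+o(1).
\]
By \eqref{Pid}, the right-hand side equals $(\mathrm{Id}+A_i)\mu_i$, where the
matrices $A_i$ satisfy $|A_i|\le C\sqrt e+o(1)$. If $e_0$ is small, we can
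invert $\mathrm{Id}+A_i$, and the estimate follows.
\end{proof}

\subsection{The deformation argument}\label{secD}

In this subsection we assume ($\Sigma$2) and ($\Sigma$3). We may suppose that
$\ell\ge1$, since otherwise ($\Sigma$1) holds. Put $m_0=m(0)$.

Fix a small $\kappa>0$ such that $0$ is the only critical point of $m$ in
$\overline B_\kappa=\{|p|\le\kappa\}$. By Sard's theorem, we may require that
the sphere $\{|p|=\kappa\}$ be transversal to $\{m=m_0\}$. Let $\nabla^\top m$
denote the gradient along this sphere. Then, for all small $\eta>0$,
\begin{equation}\label{side}
|\nabla^\top m(p)|\ge c_\kappa>0\quad\text{if }|p|=\kappa
\text{ and }|m(p)-m_0|\le3\eta .
\end{equation}
By ($\Sigma$3),
\begin{equation}\label{loj}
\eta^{-1}\inf\big\{|\nabla m(p)|:\ |p|\le\kappa,\ m(p)\le m_0-\eta\big\}
\to+\infty\quad\text{as }\eta\to0,
\end{equation}
with the convention $\inf\emptyset=+\infty$.

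Write $K^t=\{p\in\overline B_\kappa:m(p)\le m_0+t\}$. By \eqref{side}, $m$ has a
pseudogradient field near the level $m_0$ that is tangent to the sphere. The
standard deformation lemmas \cite[Chapter I]{Chang} then show that, for small
$\eta$, the inclusions induce isomorphisms
\[
C_j(m,0)\cong H_j(K^0,K^0\setminus\{0\})\cong H_j(K^0,K^{-\eta})
\cong H_j(K^{3\eta},K^{-\eta}).
\]
Represent a nonzero class of $C_j(m,0)$ by a relative cycle supported very
close to $0$, and move it for a short time by the negative gradient flow of
$m$. Let $\Gamma$ be the support of the resulting cycle and $\Gamma'$ the
support of its boundary. These sets are compact, $\Gamma\subset
K^0\cap\{|p|<\kappa/2\}$, and $m<m_0$ on $\Gamma'$. For all small $\eta$ we have
$\Gamma'\subset K^{-4\eta}$, and
\begin{equation}\label{top}
\text{the inclusion }(\Gamma,\Gamma')\to(K^{3\eta},K^{-\eta})
\text{ is nonzero in homology.}
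\end{equation}

We look for critical points in the closed set
\[
\cN_{\e,\eta}=\big\{u\in H^1:\ N(u)\le\delta_0,\ |\cP(u)|\le\kappa,\
E_\e(u)\le\sigma(m_0+2\eta),\ m(\cP(u))\ge m_0-3\eta\big\}.
\]
For sequences in these sets with $\e\to0$, the number $e$ in Lemma \ref{lower}
is at most $5\sigma\eta$. We apply that lemma and Proposition \ref{grad} along
subsequences. If $\kappa$ and $\eta$ are small and $\e$ is small depending on
$\eta$, it follows that every $u\in\cN_{\e,\eta}$ satisfies, with $p=\cP(u)$,
\begin{gather}
N(u)<\delta_0,\qquad p\in K^{3\eta},\label{inside}\\
E_\e'(u)=\mu\cdot\cP'(u)\ \Longrightarrow\
|\mu-\sigma\nabla m(p)|\le C_1\big(\eta+\sqrt\eta\,|\nabla m(p)|\big).
\label{mult}
\end{gather}
The constant $C_1$ is independent of $\eta$ and $\e$.

Call $V\in\R^\ell$ \emph{admissible} at $p\in\overline B_\kappa$ if
\[
p\cdot V<0\ \text{ in case }|p|=\kappa,\qquad
\nabla m(p)\cdot V<0\ \text{ in case }m(p)\le m_0-\eta .
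\]
The admissible vectors at $p$ form an open convex cone. Each of them is also
admissible at all nearby points of $\overline B_\kappa$.

\begin{lemma}\label{field}
Let $\eta$ be small, and let $\e$ be small depending on $\eta$. Suppose that
$E_\e$ has no critical point in $\cN_{\e,\eta}$. Then there are $\nu_\e>0$ and a
locally Lipschitz map $Y:H^1\to H^1$ with $\|Y\|\le1$ such that, for
$u\in\cN_{\e,\eta}$,
\begin{equation}\label{Y}
E_\e'(u)Y(u)<-\nu_\e,\qquad\cP'(u)Y(u)\text{ is admissible at }\cP(u).
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $u\in\cN_{\e,\eta}$ and $p=\cP(u)$. We claim that there is
an admissible vector $V$ at $p$, and that it can be chosen with $\mu\cdot V<0$
if $E_\e'(u)=\mu\cdot\cP'(u)$. There are three cases.

If $|p|<\kappa$ and $m(p)>m_0-\eta$, every vector is admissible, and $\mu\ne0$
by hypothesis.

If $|p|<\kappa$ and $m(p)\le m_0-\eta$, take $V=-\nabla m(p)$. By \eqref{mult}
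and \eqref{loj}, $|\mu-\sigma\nabla m(p)|<\sigma|\nabla m(p)|$ for small $\eta$.
Hence $\mu\cdot V<0$.

If $|p|=\kappa$, then \eqref{side} applies. With \eqref{mult}, it gives
$\mu\cdot\nabla^\top m(p)\ge\sigma c_\kappa^2-C\sqrt\eta>0$. Take
$V=-\nabla^\top m(p)-tp$ with $t>0$ small.

\textbf{Step 2.} We claim that there is $\nu_\e>0$ such that, for every
$u\in\cN_{\e,\eta}$, some vector $Y$ with $\|Y\|<1$ satisfies \eqref{Y} at $u$.
Otherwise there are $u_i\in\cN_{\e,\eta}$ for which no such vector exists with
$\nu_\e=1/i$. Let $l_i$ be the norm of $E_\e'(u_i)$ on $\ker\cP'(u_i)$.

Suppose that $l_i\ge l>0$ along a subsequence. Choose $Y^0_i\in\ker\cP'(u_i)$ of
norm $\frac12$ with $E_\e'(u_i)Y_i^0\le-l/2$. By Step 1 and Lemma \ref{fixed}
(ii), there are arbitrarily small vectors whose image under $\cP'(u_i)$ is
admissible. Adding one of them to $Y_i^0$ gives a contradiction for large $i$.

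Thus $l_i\to0$. By Lemma \ref{fixed} (iii), a subsequence of $u_i$ converges to
some $u\in\cN_{\e,\eta}$ with $E_\e'(u)=\mu\cdot\cP'(u)$. By Step 1 and Lemma
\ref{fixed} (ii), there is $Y$ with $\|Y\|<1$ such that $V=\cP'(u)Y$ is
admissible and $E_\e'(u)Y=\mu\cdot V<0$. The same $Y$ works at $u_i$ for large
$i$. This is again a contradiction.

\textbf{Step 3.} A vector that satisfies \eqref{Y} at $u$ does so at all nearby
points of $\cN_{\e,\eta}$, and the conditions \eqref{Y} are convex. We combine
these constant vectors, together with the vector $0$ on the complement of
$\cN_{\e,\eta}$, by a locally Lipschitz partition of unity.
\end{proof}

\begin{proposition}\label{DEG}
For each small $\eta>0$, the set $\cN_{\e,\eta}$ contains a critical point of
$E_\e$ for all sufficiently small $\e$.
\end{proposition}

\begin{proof}
Suppose not, and let $Y$ be given by Lemma \ref{field}. Extend $m$ smoothly to
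$\R^\ell$. Let $\chi:\R\to[0,1]$ be Lipschitz, with $\chi=0$ exactly on
$(-\infty,m_0-2\eta]$ and $\chi=1$ on $[m_0-\eta,\infty)$. Let $\Psi_t$ be the
flow of the bounded, locally Lipschitz field $\chi(m(\cP(u)))\,Y(u)$.

The set $\cN_{\e,\eta}$ is positively invariant. Indeed, consider a point $u$ of
this set that is not a rest point. Then $N(u)<\delta_0$ by \eqref{inside}, and
$m(\cP(u))>m_0-2\eta$. By \eqref{Y}, the energy is strictly decreasing at $u$,
and so is $|\cP|$ if $|\cP(u)|=\kappa$. Hence the orbit cannot leave at $u$.

Again by \eqref{Y}, an orbit in $\cN_{\e,\eta}$ that reaches the set
$\{m\circ\cP\le m_0-\eta\}$ stays there. Before it does so, its energy decreases
at a rate at least $\nu_\e$. Since $E_\e\ge0$, there is a time $t_*$ such that
\begin{equation}\label{exit}
\cP\big(\Psi_{t_*}(\cN_{\e,\eta})\big)\subset K^{-\eta}.
\end{equation}

Let $(w^\e)$ be an optimal family, and consider the continuous map
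$\Gamma\ni p\mapsto w^\e_p\in H^1$. By Corollary \ref{C2}, for small $\e$ we have
$E_\e(w^\e_p)\le\sigma(m_0+\eta)$ on $\Gamma$, and $\cP(w_p^\e)$ is uniformly
close to $p$. Also $N(w^\e_p)\le C\kappa+o(1)<\delta_0$. Thus each $w_p^\e$
either belongs to $\cN_{\e,\eta}$ or is a rest point with
$\cP(w^\e_p)\in K^{-2\eta}$. The second alternative holds for $p\in\Gamma'$.
By \eqref{inside},
\[
p\mapsto\cP\big(\Psi_t(w_p^\e)\big),\qquad0\le t\le t_*,
\]
is a homotopy of maps $(\Gamma,\Gamma')\to(K^{3\eta},K^{-\eta})$. At $t=0$ this
map is homotopic to the inclusion along straight segments. At $t=t_*$ it takes
values in $K^{-\eta}$, by \eqref{exit}. This contradicts \eqref{top}.
\end{proof}

\section{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $v=v^\e$, $t_\e$ and $u_\e$ be as in Proposition \ref{ND}. Since $(v^\e)$ is
optimal and $t_\e\to0$, the family $(u_\e)$ is optimal by Corollary \ref{C2}.
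Lemma \ref{conc} gives (i).

We prove (ii) in $\Omega$; the other side is treated in the same way. The
argument is a variant of the density estimate of Caffarelli and C\'ordoba
\cite{CC}. The hypotheses on $z_1$ and (W2) give, for all $z\in\R^k$,
\begin{equation}\label{well}
W(z)+1-\psi_1(z)+\psi_0(z)\le C|z-z_1|^2
\le C'\Big(W(z)+(1-\psi_1(z))^{\frac n{n-1}}\Big).
\end{equation}
Fix a small $\varrho_0>0$. For $\varrho\ge\varrho_0$, put
$U_\varrho=\{x\in\Omega:\dd(x)>\varrho\}$ and
\[
S(\varrho)=\int_{U_\varrho}\big(\e^2|dv|^2+|v-z_1|^2\big),\qquad
A=S(\varrho)-S(\varrho+\e),\qquad
\mathsf e(w)=\int_{U_\varrho}e_\e(w).
\]
By Lemma \ref{conc}, $S(\varrho)$ and $\mathsf e(v)$ tend to $0$ as $\e\to0$,
uniformly in $\varrho\ge\varrho_0$.

Take a Lipschitz function $\chi:M\to[0,1]$ with $\chi=1$ on $U_{\varrho+\e}$,
$\chi=0$ outside $U_\varrho$, and $|d\chi|\le1/\e$. Set
$w=z_1+(1-\chi)(v-z_1)$. By \eqref{well} and $\cP(v)=0$,
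\[
\mathsf e(w)\le CA/\e,\qquad|\cP(w)|\le CS(\varrho),\qquad
N(w)\le N(v)+CS(\varrho)<\delta_0 .
\]
We claim that
\begin{equation}\label{qm}
\mathsf e(v)\le C\Theta,\qquad\text{where }\Theta:=A/\e+S(\varrho)^2 .
\end{equation}
This is clear if $\mathsf e(v)\le\mathsf e(w)$. Otherwise, by \eqref{C3}, the
$C^2(B^-)$ norm of $E_\e(w_t)-E_\e(v_t)$ is at most $C\mathsf e(v)=o(1)$. Hence
\eqref{almost} applies to $w$, and its last term is at most $C\mathsf e(v)^2$.
By \eqref{pull},
$E_\e(w_{t_\e})-E_\e(v_{t_\e})\le C\mathsf e(w)-c\,\mathsf e(v)$. Therefore
\[
c\,\mathsf e(v)\le C\mathsf e(w)+CS(\varrho)^2+C\mathsf e(v)^2,
\]
and \eqref{qm} follows.

The function $b=\chi\,(1-\psi_1(v))$ vanishes outside $\Omega$. By the Sobolev
inequality, \eqref{MM}, \eqref{well} and \eqref{qm},
\[
\|b\|_{L^{n/(n-1)}}\le C\int_M|db|\le C\big(\mathsf e(v)+A/\e\big)\le C\Theta .
\]
The second inequality in \eqref{well} now gives
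\[
S(\varrho)=A+S(\varrho+\e)\le C\big(\e\Theta+\Theta^{\frac n{n-1}}\big).
\]
Thus $\Theta\ge c\min\{S(\varrho)/\e,\,S(\varrho)^{1-1/n}\}$. Since
$S(\varrho)=o(1)$, the term $S(\varrho)^2$ in $\Theta$ can be absorbed, and
\[
S(\varrho)-S(\varrho+\e)\ge c\min\big\{S(\varrho),\,
\e S(\varrho)^{1-\frac1n}\big\}.
\]
We iterate this inequality, starting from $\varrho_0$. As long as $S\ge\e^n$,
each step decreases $S^{1/n}$ by at least $c\e/n$. So $S\le\e^n$ after
$o(1/\e)$ steps. From then on, each step multiplies $S$ by at most $1-c$. It
follows that $S(2\varrho_0)\le\exp(-c\varrho_0/\e)$ for small $\e$.

Since $\Phi_{t_\e}\to\mathrm{id}$, the norm of $u_\e-z_1$ in
$L^2(U_{3\varrho_0})$ is exponentially small. We also have
$|\nabla W(z)|\le C|z-z_1|$. Moser iteration on balls of radius $\e$, applied to
all components of \eqref{eq} at once, gives
\[
\sup_{U_{4\varrho_0}}|u_\e-z_1|\le
C\e^{-n/2}\|u_\e-z_1\|_{L^2(U_{3\varrho_0})}.
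\]
As $\varrho_0$ is arbitrarily small, this proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By Proposition \ref{DEG} and a diagonal argument, there are numbers
$\eta_\e\to0$ and critical points $u_\e\in\cN_{\e,\eta_\e}$, defined for all
small $\e$, for which \eqref{mult} holds. Taking $\mu=0$ there, we get
$|\nabla m(\cP(u_\e))|\le C\eta_\e$. Since $0$ is the only critical point of $m$
in $\overline B_\kappa$, it follows that $\cP(u_\e)\to0$. Also
$\limsup E_\e(u_\e)\le\sigma m_0$. Lemma \ref{lower} then gives $N(u_\e)\to0$.
Thus $(u_\e)$ is optimal, and Lemma \ref{conc} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose $R$ such that the wells lie in $\{|z|<R\}$ and $\nabla W(z)\cdot z\ge0$
for $|z|\ge R$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on
$[0,R+1]$ and $\chi=1$ on $[R+2,\infty)$. Put
\[
\widetilde W(z)=(1-\chi(|z|))W(z)+\chi(|z|)K|z|^2,
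\]
where $K|z|^2\ge W(z)$ for $R\le|z|\le R+2$. Then $\widetilde W$ satisfies (W1)
and (W2), and $\nabla\widetilde W(z)\cdot z\ge0$ for $|z|\ge R$. The radial
retraction onto $\{|z|\le R\}$ is $1$-Lipschitz and increases neither $W$ nor
$\widetilde W$. Hence the distances between the wells are unchanged.

Apply the theorems to $\widetilde W$, and test the equation with
$(1-R/|u_\e|)^+u_\e$. If $k=1$ or $F(x,\alpha)=|\alpha|$, this gives
$d(|u_\e|-R)^+=0$. So $(|u_\e|-R)^+$ is constant, and by concentration the
constant is $0$ for small $\e$. Thus $u_\e$ solves the original system.
\end{proof}

\section{Appendix}

We construct an optimal family. Let $\delta>0$, and take a polygonal curve from
$Z_1$ to $Z_0$ whose $d_W$-length is less than $\sigma+\delta$. Parametrize it
on a bounded interval so that $|q'|=\sqrt{2W(q)+\delta_*^2}$, and extend it by
constants to $q:\R\to\R^k$. On that interval,
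$\frac12|q'|^2+W(q)\le|q'|\sqrt{2W(q)+\delta_*^2}$. For small $\delta_*>0$ we
therefore have
\[
\int_\R\Big(\tfrac12|q'|^2+W(q)\Big)\le\sigma+2\delta .
\]
Put $f(y)=F((y,0),ds)$, and define
\[
w^\e(y,s)=q\Big(\frac s{\e f(y)}\Big)
\]
near $\Sigma$. For small $\e$, this map extends to $M$ by $q(-\infty)\in Z_1$ in
$\Omega$ and by $q(+\infty)\in Z_0$ outside $\Omega$. Its energy is supported in
a layer $|s|\le C\e$, where
\[
F\big(x,d(w^\e)^a\big)=\e^{-1}|q_a'|\,(1+O(\e)),\qquad\vartheta=1+O(\e).
\]
The substitution $s=\e f(y)t$ gives
\[
\limsup_{\e\to0}E_\e(w^\e)\le(\sigma+2\delta)\int_\Sigma f
=(\sigma+2\delta)\,m(0).
\]
Clearly $N(w^\e)\to0$. Letting $\delta$ tend to $0$ slowly with $\e$, we obtain
an optimal family.

\end{document}
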